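\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\st}{\:|\:}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\F}{{\mathcal{F}}}
\newcommand{\HH}{{\mathcal{H}}}
\newcommand{\X}{{\mathcal{X}}}
\newcommand{\tr}{{\mathrm{tr}}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Benedicks' Theorem with Multiplicity]
{The Sharp Exponent in Benedicks' Theorem with Multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
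For vector-valued functions on $\RR^d$, with the components of the function
and of its Fourier transform taken in two different orthonormal bases, the
best exponent in the quantitative form of Benedicks' theorem is
$\max(1/d,1/2)$.  Thus the exponent $1/d$, which is conjectured for scalar
functions, fails for vector-valued functions in every dimension $d\ge3$.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

By the theorem of Benedicks \cite{Benedicks} and Amrein-Berthier \cite{AB},
a nonzero function which vanishes outside a set $S\subseteq\RR^d$ of finite
measure has part of its Fourier transform outside any set $\Sigma$ of finite
measure.  The basic quantitative question is how small that part can be.
Write $\F f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}\,dx$, and let $\norm{f}_E$
denote the $L^2$ norm of $f$ over a set $E$.  Nazarov \cite{Nazarov} proved
that there is an absolute constant $C$ such that
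\begin{equation}\label{E:nazarov}
\norm{f}^2\le Ce^{C\abs{S}\abs{\Sigma}}
\left(\norm{f}_{S^c}^2+\norm{\F f}_{\Sigma^c}^2\right)
\end{equation}
for all $f\in L^2(\RR)$ and all $S,\Sigma\subseteq\RR$ of finite measure.  In
dimension $d$, the Gaussian leads one to expect
$(\abs{S}\abs{\Sigma})^{1/d}$ in the exponent (see \cite{Jaming}).  We find
the exact exponent for vector-valued functions in every dimension.  When
$d\ge3$, it is larger than the Gaussian predicts.

Identify $L^2(\RR^d)\otimes\CC^N$ with $L^2(\RR^d\times\{1,\dots,N\})$, the
second factor carrying counting measure.  For a unitary $N\times N$ matrix
$U$, put
\begin{equation*}
\F_U=\F\otimes U,\qquad \kappa(U)=\max_{j,k}\abs{U_{jk}}.
\end{equation*}
So $\F_Uf$ is the Fourier transform of $f$, written in a second orthonormal
basis of $\CC^N$, and $\kappa(U)$ is the {\em coherence} of the two bases.
Since the Schr\"odinger representation of the Heisenberg group is
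irreducible, the $\F_U$ are exactly the unitary operators which exchange
translations and modulations in the way that $\F$ does, when that
representation is taken with multiplicity $N$.  The kernel of $\F_U$ is
bounded by $\kappa(U)$, so the role of $\abs{S}\abs{\Sigma}$ is played by
$\kappa(U)^2\abs{S}\abs{\Sigma}$.  If $U$ is the Fourier transform of a finite
abelian group $G$, this is the product of dual Haar measures on
$\RR^d\times G$ and its dual.

Let $\Gamma_d(K)$ be the least constant such that
\begin{equation*}
\norm{f}^2\le\Gamma_d(K)\norm{\F_Uf}_{\Sigma^c}^2
\end{equation*}
for all $N$ and $U$, all sets $S,\Sigma$ of finite measure with
$\kappa(U)^2\abs{S}\abs{\Sigma}\le K$, and all $f\in L^2$ vanishing outside
$S$.  Throughout, $c$ and $C$ are positive constants which depend only on $d$.

\begin{thm}\label{T:main}
Let $\gamma=\max(1/d,1/2)$.  Then for all $K\ge C$,
\begin{equation*}
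e^{cK^\gamma}\le\Gamma_d(K)\le e^{CK^\gamma}.
\end{equation*}
\end{thm}

Our main point is the lower bound for $d\ge3$.  It holds even when $U$ is
required to be entrywise close to the Fourier transform of a finite abelian
group.  For $N=2^p$, let
\begin{equation*}
W_N=W_2^{\otimes p},\qquad
W_2=\frac{1}{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix}
\end{equation*}
be the {\em Walsh matrix}, i.e.\ the Fourier transform of $(\ZZ/2\ZZ)^p$.

\begin{thm}\label{T:example}
Let $d\ge1$, $L\ge1$ and $0<\eps\le1$.  There exist a power of two $N$, a
unitary matrix $U$ with
\begin{equation*}
\abs{U_{jk}-(W_N)_{jk}}\le\eps N^{-1/2}\quad\text{for all $j,k$},
\end{equation*}
a set $S\subseteq\RR^d\times\{1,\dots,N\}$ with
$\abs{S}\le C\eps^{-1}LN^{1/2}$, and a nonzero Schwartz function $f$ such that
\begin{equation*}
\F_Uf=f,\qquad\norm{f}_{S^c}\le e^{-L}\norm{f}.
\end{equation*}
\end{thm}

Here $\kappa(U)^2\abs{S}^2\le C\eps^{-2}L^2$ in every dimension, whereas a
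Gaussian needs a product of measures of order $L^d$ to be equally well
concentrated.

For scalar functions on $\RR^d$, Jaming \cite{Jaming} proved
\eqref{E:nazarov}, and improved it to the expected bound when one of the sets
is close to a ball in the sense of mean width.  Coherence was brought into
uncertainty principles for pairs of bases by Elad and Bruckstein \cite{EB},
among others.  Inequalities of Amrein-Berthier type for pairs of bases, and
for homogeneous integral operators with bounded kernel, are due to Ghobber
and Jaming \cite{GJ1,GJ2}.  Vemuri \cite{Vemuri} proved that the Weyl
transform of a nonzero function supported on a set of finite measure has
infinite rank.  Our example is built from Weyl transforms of compactly
supported functions, and the multiplicity $N$ makes room for their large
rank.  We obtain them from the wave equation, following Cheeger, Gromov and
Taylor \cite{CGT}; Bauerschmidt \cite{Bauerschmidt} used the same device to
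split Green's functions into positive pieces of finite range.

The example uses both a large $N$ and the freedom to choose $U$, and we do
not settle the scalar conjecture for $d\ge3$.  Theorem \ref{T:example} does
show that no argument which applies to all the transforms $\F_U$ can lower
the exponent below $1/2$.  It is proved in sections \ref{S:wavelet} and
\ref{S:walsh}.  The matching upper bound is deduced from \eqref{E:nazarov} in
section \ref{S:slicing}.

\section{The wavelet realization}\label{S:wavelet}

Let $H=-\Delta+4\pi^2\abs{x}^2$.  The Hermite functions $h_n$,
$n\in\ZZ_{\ge0}^d$, are real, form an orthonormal basis of $L^2(\RR^d)$, and
satisfy
\begin{equation*}
Hh_n=E_nh_n,\qquad E_n=2\pi(2\abs{n}+d),\qquad\F h_n=(-i)^{\abs{n}}h_n,
\end{equation*}
where $\abs{n}=n_1+\dots+n_d$.  Let $\HH_M$ be the span of the $h_n$ with
$\abs{n}\le M$, and $\Pi_M$ the orthogonal projection onto it.  We write
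$u\otimes\bar v$ for the operator $g\mapsto\ip{g}{v}u$.

Fix a real, even function $\chi\in C_c^\infty(-1,1)$, not identically zero,
and put
\begin{equation*}
\begin{aligned}
\phi(s)=&\;\int\chi(r)\cos(rs)\,dr,\\
\psi(s)=&\;s^{2d}\phi(s)=(-1)^d\int\chi^{(2d)}(r)\cos(rs)\,dr.
\end{aligned}
\end{equation*}
Both are real Schwartz functions.  Scale $\chi$ so that
$\int_0^\infty\psi(s)^2\,ds/s=1$.

Let $\Omega=\RR^d\times(0,\infty)$, with the measure $dm=dy\,dt/t$.  For
$\omega=(y,t)\in\Omega$, let $B_\omega$ be the closed ball with center $y$
and radius $t$, and define
\begin{equation*}
b_\omega=\sum_n\psi(t\sqrt{E_n})\,h_n(y)\,h_n.
\end{equation*}
Every Schwartz seminorm of $h_n$ grows at most polynomially in $n$.  So the
series converges in the Schwartz space, uniformly for $\omega$ in compact
sets.  In particular, $b_\omega$ is a real Schwartz function which depends
continuously on $\omega$.

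\begin{lem}\label{L:support}
Both $b_\omega$ and $H^{-d}b_\omega$ vanish outside $B_\omega$.
\end{lem}

\begin{proof}
Let $g\in C_c^\infty(\RR^d\setminus B_\omega)$.  The function
$u(r,\cdot)=\cos(r\sqrt H)g$ is a smooth solution of
$u_{rr}=\Delta u-4\pi^2\abs{x}^2u$, with $u(0,\cdot)=g$ and $u_r(0,\cdot)=0$.
By the energy inequality on a light cone, this equation propagates at speed
at most one, so $u(r,y)=0$ for $\abs{r}\le t$.  Hence
\begin{equation*}
\begin{aligned}
\ip{g}{b_\omega}
=&\;(\psi(t\sqrt H)g)(y)=(-1)^d\int\chi^{(2d)}(r)u(rt,y)\,dr=0,\\
\ip{g}{H^{-d}b_\omega}
=&\;t^{2d}(\phi(t\sqrt H)g)(y)=t^{2d}\int\chi(r)u(rt,y)\,dr=0.
\end{aligned}
\end{equation*}
\end{proof}

\begin{lem}\label{L:estimates}
For all $g\in L^2(\RR^d)$ and $t>0$,
\begin{gather}
\int_\Omega\abs{\ip{g}{b_\omega}}^2\,dm(\omega)=\norm{g}^2,
\label{E:calderon}\\
\int_{\RR^d}\norm{b_{(y,t)}}_1^2\abs{B_{(y,t)}}\,dy\le C\min(1,t^{-2}),
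\label{E:cost}\\
\int_{\RR^d}\norm{H^{-d}b_{(y,t)}}^2\,dy\le Ct^{2d}.
\label{E:decay}
\end{gather}
\end{lem}

\begin{proof}
The integral of $\abs{\ip{g}{b_{(y,t)}}}^2$ with respect to $y$ is
$\sum_n\psi(t\sqrt{E_n})^2\abs{\ip{g}{h_n}}^2$.  Integrating against $dt/t$
gives \eqref{E:calderon}, which is Calder\'on's formula for $H$.

There are at most $(k+1)^{d-1}$ indices $n$ with $\abs{n}=k$.  So if $\beta$
is either $\phi$ or $\psi$, then
\begin{equation*}
\sum_n\beta(t\sqrt{E_n})^2
\le C\sum_{k\ge1}\frac{k^{d-1}}{(1+t^2k)^{d+1}}
\le Ct^{-2d}\min(1,t^{-2}).
\end{equation*}
By Lemma \ref{L:support},
$\norm{b_\omega}_1^2\le\abs{B_\omega}\norm{b_\omega}^2$.  Thus the left side
of \eqref{E:cost} is at most $Ct^{2d}\sum_n\psi(t\sqrt{E_n})^2$.  The left
side of \eqref{E:decay} equals $t^{4d}\sum_n\phi(t\sqrt{E_n})^2$.  Both
estimates follow.
\end{proof}

The integral in \eqref{E:cost} will control the measure of $S$, and the one in
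\eqref{E:decay} the size of $f$.  Each halving of $t$ costs a bounded amount
of measure and gains a fixed factor in accuracy, whatever the dimension.  To
pass to finitely many components we use an observation which goes back to
Richter \cite{Richter}.

\begin{lem}\label{L:cone}
Let $\Xi$ be an integrable function on a measure space, with values in a
finite dimensional real vector space.  Then $\int\Xi$ is a finite linear
combination of values of $\Xi$, with nonnegative coefficients.
\end{lem}

\begin{proof}
We use induction on the dimension of the span $Z$ of the values of $\Xi$, the
case $Z=0$ being trivial.  Suppose $\int\Xi$ is not in the convex cone
generated by these values.  Then there is a nonzero linear functional
$\lambda$ on $Z$ with $\lambda\circ\Xi\ge0$ and $\lambda(\int\Xi)\le0$, and
so $\lambda\circ\Xi=0$ almost everywhere.  Discarding a null set lowers the
dimension of $Z$ without changing the integral, and the inductive hypothesis
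gives a contradiction.
\end{proof}

\begin{prop}\label{P:frame}
For every $L\ge1$, there exist $M$, nonzero real functions
$v_1,\dots,v_q\in\HH_M$ and measurable sets $D_1,\dots,D_q\subseteq\RR^d$
such that
\begin{gather}
\sum_j v_j\otimes\bar v_j=\Pi_M,\label{E:frame}\\
\sum_j\norm{v_j}_1^2\abs{D_j}\le CL,\label{E:frame-cost}\\
\sum_j\norm{H^{-d}v_j}_{D_j^c}^2\le e^{-2L}\sum_j\norm{H^{-d}v_j}^2.
\label{E:frame-decay}
\end{gather}
\end{prop}

\begin{proof}
Put $\delta=E_0^{-2d}e^{-2L}$.  By \eqref{E:decay}, if $t_0=ce^{-L}$ with $c$
small, the integral of $\norm{H^{-d}b_\omega}^2$ over $\{t<t_0\}$ is at most
$\delta/4$.  By \eqref{E:calderon}, its integral over all of $\Omega$ is
$\sum_nE_n^{-2d}$, which is finite.  So there is a compact set
$Q\subseteq\{t\ge t_0\}$ with
\begin{equation*}
\int_{\Omega\setminus Q}\norm{H^{-d}b_\omega}^2\,dm\le\delta/2.
\end{equation*}
By \eqref{E:cost},
\begin{equation*}
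\int_Q\norm{b_\omega}_1^2\abs{B_\omega}\,dm
\le C\int_{t_0}^\infty\min(1,t^{-2})\,\frac{dt}{t}\le CL.
\end{equation*}

Let $D_\omega=B_\omega$ if $\omega\in Q$, and $D_\omega=\emptyset$ otherwise.
As $M\to\infty$, $\Pi_Mb_\omega\to b_\omega$ in the Schwartz space, uniformly
on $Q$.  By Lemma \ref{L:support}, it follows that
$\norm{H^{-d}\Pi_Mb_\omega}_{B_\omega^c}\to0$ uniformly on $Q$.  Outside $Q$
we use $\norm{H^{-d}\Pi_Mb_\omega}\le\norm{H^{-d}b_\omega}$.  Since
$m(Q)<\infty$, we may fix $M$ so that
\begin{equation*}
\int_\Omega\norm{\Pi_Mb_\omega}_1^2\abs{D_\omega}\,dm\le CL,\qquad
\int_\Omega\norm{H^{-d}\Pi_Mb_\omega}_{D_\omega^c}^2\,dm\le\delta.
\end{equation*}
Apply Lemma \ref{L:cone} to
\begin{equation*}
\Xi(\omega)=\left(\Pi_Mb_\omega\otimes\overline{\Pi_Mb_\omega},\
\norm{\Pi_Mb_\omega}_1^2\abs{D_\omega},\
\norm{H^{-d}\Pi_Mb_\omega}_{D_\omega^c}^2\right),
\end{equation*}
whose first component is integrable, with integral $\Pi_M$, by
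\eqref{E:calderon}.  We get $\int\Xi\,dm=\sum_j\alpha_j\Xi(\omega_j)$ with
$\alpha_j\ge0$.  Put $v_j=\sqrt{\alpha_j}\,\Pi_Mb_{\omega_j}$ and
$D_j=D_{\omega_j}$, and omit those $v_j$ which are zero.  Then
\eqref{E:frame} and \eqref{E:frame-cost} hold, and the left side of
\eqref{E:frame-decay} is at most $\delta$.  This suffices, because
\begin{equation*}
\sum_j\norm{H^{-d}v_j}^2=\tr(H^{-2d}\Pi_M)\ge E_0^{-2d}.\qedhere
\end{equation*}
\end{proof}

\section{The Walsh embedding}\label{S:walsh}

Fix $L$, $\eps$, and the objects given by Proposition \ref{P:frame}.  We will
embed $\HH_M$ in $\CC^N$, and change the Walsh matrix so that it acts as
$\F^{-1}$ on the image.  Let $N=2^p$ be large, $W=W_N$ and
$\tau=\eps/(2\sqrt N)$.  In this section, the constants implied by $O(\cdot)$
may depend on everything except $N$.

Let $n_j=2^{p_j}$ be the power of two such that
\begin{equation}\label{E:block-size}
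\norm{v_j}_1^2/\tau\le n_j<2\norm{v_j}_1^2/\tau.
\end{equation}
Each $n_j$ is of the order of $\sqrt N$.  So we may assume that $n_j\ge2$ for
all $j$, and that $q\max_jn_j\le N$.

\begin{lem}\label{L:blocks}
There exist disjoint sets $I_1,\dots,I_q\subseteq\{1,\dots,N\}$ and unit
vectors $u_1,\dots,u_q\in\CC^N$ such that
\begin{enumerate}
\item $I_j$ has $n_j$ elements, and the entries of $u_j$ have modulus
$n_j^{-1/2}$ on $I_j$ and vanish elsewhere;
\item all entries of $Wu_j$ have modulus $N^{-1/2}$;
\item $\ip{Wu_j}{u_k}=0$ for all $j,k$.
\end{enumerate}
\end{lem}

\begin{proof}
Identify the index set with $\{0,1\}^p$.  Since $q\max_jn_j\le N$, there are
words $a_j\in\{0,1\}^{p-p_j}$ such that the sets
$I_j=\{a_j\}\times\{0,1\}^{p_j}$ are disjoint.  Let $z=(1,i)/\sqrt2$.  Then
$W_2z=(1+i,1-i)/2$.  So the entries of both $z$ and $W_2z$ have modulus
$2^{-1/2}$, and $\ip{W_2z}{z}=0$.  Put
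$u_j=\delta_{a_j}\otimes z^{\otimes p_j}$, where $\delta_{a_j}$ is the
standard basis vector indexed by $a_j$.  The first two assertions are
checked factor by factor.  The third holds because the last tensor factor of
every $u_j$ is $z$.
\end{proof}

Define $J:\HH_M\to\CC^N$ by $Jg=\sum_j\ip{g}{v_j}u_j$.  The $u_j$ are
orthonormal, so $J$ is an isometry by \eqref{E:frame}.  Let $\X$ be its
range, and put
\begin{equation*}
P=JJ^*,\qquad V=J\F^{-1}J^*,\qquad U=W-WP-PW+WPW+V.
\end{equation*}
Thus $P$ is the orthogonal projection onto $\X$.  Since $\F$ preserves
$\HH_M$, the operator $V$ is unitary on $\X$ and zero on $\X^\perp$.

\begin{prop}\label{P:unitary}
The matrix $U$ is unitary, and $UJ=J\F^{-1}$.  If $N$ is large enough, every
entry of $U-W$ has modulus at most $\eps N^{-1/2}$.
\end{prop}

\begin{proof}
We have $W=W^*=W^{-1}$, and $W\X\perp\X$ by Lemma \ref{L:blocks}(3).  For
$x\in\X$, it follows that $PWx=VWx=0$, and therefore
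\begin{equation*}
Ux=Vx,\qquad U(Wx)=x-0-x+Wx+0=Wx.
\end{equation*}
The orthogonal complement of $\X\oplus W\X$ is invariant under $W$, and $U=W$
on it.  So $U$ maps each of these three orthogonal subspaces unitarily onto
itself, and $UJ=VJ=J\F^{-1}$.

For the entries, observe that
\begin{equation*}
V=\sum_{j,k}\ip{\F^{-1}v_k}{v_j}\,u_j\otimes\bar u_k,\qquad
P=\sum_{j,k}\ip{v_k}{v_j}\,u_j\otimes\bar u_k.
\end{equation*}
The matrices $u_j\otimes\bar u_k$ are supported on the disjoint sets
$I_j\times I_k$.  On such a set, the entries of $V$ have modulus at most
\begin{equation*}
\frac{\norm{\F^{-1}v_k}_\infty\norm{v_j}_1}{\sqrt{n_jn_k}}
\le\frac{\norm{v_k}_1\norm{v_j}_1}{\sqrt{n_jn_k}}\le\tau,
\end{equation*}
by \eqref{E:block-size}.  The number of terms in $P$, and their coefficients,
do not depend on $N$.  So by Lemma \ref{L:blocks}, the entries of $WP$ and of
$PW=(WP)^*$ are $O(N^{-3/4})$, and those of $WPW$ are $O(N^{-1})$.  Hence the
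entries of $U-W$ have modulus at most $\tau+O(N^{-3/4})$, which is less than
$\eps N^{-1/2}$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:example}]
Take $N$ and $U$ as in Proposition \ref{P:unitary}, and let
\begin{equation*}
f=\sum_jH^{-d}v_j\otimes u_j\in L^2(\RR^d)\otimes\CC^N,\qquad
S=\bigcup_jD_j\times I_j.
\end{equation*}
Since $v_j$ and $h_n$ are real, $\ip{v_j}{h_n}=\ip{h_n}{v_j}$, and so
\begin{equation*}
f=\sum_{\abs{n}\le M}E_n^{-d}\,h_n\otimes Jh_n.
\end{equation*}
This is a nonzero Schwartz function.  Now $\F h_n=(-i)^{\abs{n}}h_n$ and
$UJh_n=i^{\abs{n}}Jh_n$, so $\F_Uf=f$.  By \eqref{E:block-size} and
\eqref{E:frame-cost},
\begin{equation*}
\abs{S}=\sum_jn_j\abs{D_j}\le\frac{2}{\tau}\sum_j\norm{v_j}_1^2\abs{D_j}
\le C\eps^{-1}LN^{1/2}.
\end{equation*}
The $u_j$ are unit vectors supported on the disjoint sets $I_j$, so
\eqref{E:frame-decay} says precisely that
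$\norm{f}_{S^c}^2\le e^{-2L}\norm{f}^2$.
\end{proof}

\begin{cor}\label{C:lower}
The lower bound in Theorem \ref{T:main} holds.
\end{cor}

\begin{proof}
Let $d\ge2$.  Apply Theorem \ref{T:example} with $\eps=1$ and $L=c\sqrt K$.
Then $\kappa(U)\le2N^{-1/2}$, so $\kappa(U)^2\abs{S}^2\le K$ if $c$ is small.
The function $g=1_Sf$ satisfies $\norm{g}\ge\norm{f}/2$ and
\begin{equation*}
\norm{\F_Ug}_{S^c}\le\norm{\F_Uf}_{S^c}+\norm{f-g}\le2e^{-L}\norm{f}.
\end{equation*}
Thus $\Gamma_d(K)\ge e^{2L}/16$.  For $d=1$, argue in the same way with
$N=1$, $f(x)=e^{-\pi x^2}$ and $S=[-\sqrt K/2,\sqrt K/2]$, where one may take
$L=cK$.
\end{proof}

\section{The slicing argument}\label{S:slicing}

It remains to show that the example cannot be improved.  In this section, $Y$
is the product of a Euclidean space (possibly of dimension zero) and a finite
set, and $T$ is a unitary operator on $L^2(Y)$.  We write $\F_k$ for the
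Fourier transform on $\RR^k$.

\begin{defn}
Let $a>0$ and $0<k_0\le\infty$.  We say that $T$ is of {\em type} $(a,k_0)$
if
\begin{equation*}
\norm{h}^2\le e^{a\abs{A}\abs{B}}\norm{Th}_{B^c}^2
\end{equation*}
whenever $A,B\subseteq Y$ have finite measure, $\abs{A}\abs{B}\le k_0$, and
$h$ vanishes outside $A$.  Equivalently,
$\norm{Th}_B^2\le(e^{a\abs{A}\abs{B}}-1)\norm{Th}_{B^c}^2$.
\end{defn}

We allow no constant in front of the exponential, because the inequality will
be applied infinitely many times in succession.

\begin{lem}\label{L:small}
Suppose $\norm{Th}_\infty\le\kappa\norm{h}_1$ for all $h\in L^1\cap L^2$.
Then $T$ is of type $(2\kappa^2,1/(2\kappa^2))$.  If moreover, for some
$C_1\ge1$,
\begin{equation*}
\norm{h}^2\le C_1e^{C_1\kappa^2\abs{A}\abs{B}}\norm{Th}_{B^c}^2
\end{equation*}
for all $A,B$ of finite measure and all $h$ vanishing outside $A$, then $T$ is
of type $(3C_1\kappa^2,\infty)$.
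\end{lem}

\begin{proof}
Let $x=\kappa^2\abs{A}\abs{B}$.  Then
$\norm{Th}_B^2\le\kappa^2\abs{B}\norm{h}_1^2\le x\norm{h}^2$.  If $x\le1/2$,
use $(1-x)^{-1}\le e^{2x}$.  If $x\ge1/2$, use $C_1\le e^{2C_1x}$.
\end{proof}

By \eqref{E:nazarov} and Lemma \ref{L:small}, both $\F_1$ and $\F_1^{-1}$ are
of type $(a_0,\infty)$ for an absolute constant $a_0$.

\begin{prop}\label{P:slicing}
Let $T$ be of type $(a,k_0)$.  Let $S,\Sigma\subseteq\RR\times Y$ have finite
measure, and let $\theta>0$ satisfy $2\abs{\Sigma}/\theta\le k_0$.  If
$f\in L^2(\RR\times Y)$ vanishes outside $S$, then
\begin{equation*}
\norm{f}^2\le2\exp\left(6a_0\theta\abs{S}+12a\abs{\Sigma}/\theta\right)
\norm{(\F_1\otimes T)f}_{\Sigma^c}^2.
\end{equation*}
\end{prop}

\begin{proof}
Define two functions of $(x,\eta)\in\RR\times Y$ by
\begin{equation*}
g_1=(I\otimes T)f,\qquad
g_2=(\F_1^{-1}\otimes I)\left(1_\Sigma\,(\F_1\otimes T)f\right).
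\end{equation*}
Then $\norm{g_1}=\norm{f}$ and
$\norm{g_1-g_2}=\norm{(\F_1\otimes T)f}_{\Sigma^c}$.  Put
\begin{equation*}
s(x)=\abs{\{y\st(x,y)\in S\}},\qquad
\sigma(\eta)=\abs{\{\xi\st(\xi,\eta)\in\Sigma\}}.
\end{equation*}
For almost every $x$, the slice $g_1(x,\cdot)$ is the image under $T$ of a
function which vanishes outside a set of measure $s(x)$.  For almost every
$\eta$, the slice $g_2(\cdot,\eta)$ is the image under $\F_1^{-1}$ of a
function which vanishes outside a set of measure $\sigma(\eta)$.

For $j\in\ZZ$, let $A_j=\{s>2^j\}$ and $B_j=\{\sigma>\theta2^j\}$.  Then
\begin{equation}\label{E:dyadic}
\sum_j2^j\abs{A_j}\le2\abs{S},\qquad
\sum_j2^j\abs{B_j}\le2\abs{\Sigma}/\theta,
\end{equation}
and $2^{j+1}\abs{B_j}\le2\abs{\Sigma}/\theta\le k_0$ by Chebyshev's
inequality.  Consider the increasing sequence of rectangles
\begin{equation*}
R_{2j}=A_j^c\times B_j^c,\qquad R_{2j+1}=A_{j+1}^c\times B_j^c.
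\end{equation*}
Their union is almost all of $\RR\times Y$.  Their intersection is
$\{s=0\}\times\{\sigma=0\}$, on which $g_1$ and $g_2$ vanish almost
everywhere.

Put $\lambda_{2j}=a_0\theta2^j\abs{A_j}$ and
$\lambda_{2j+1}=a2^{j+1}\abs{B_j}$.  We have
$R_{2j+1}\setminus R_{2j}\subseteq A_j\times B_j^c$.  Using the type of
$\F_1^{-1}$ on each slice with $\eta\notin B_j$, and integrating, we get
\begin{equation*}
\norm{g_2}_{R_{2j+1}\setminus R_{2j}}^2
\le(e^{\lambda_{2j}}-1)\norm{g_2}_{R_{2j}}^2.
\end{equation*}
Similarly $R_{2j+2}\setminus R_{2j+1}\subseteq A_{j+1}^c\times B_j$, and using
the type of $T$ on each slice with $x\notin A_{j+1}$, we get
\begin{equation*}
\norm{g_1}_{R_{2j+2}\setminus R_{2j+1}}^2
\le(e^{\lambda_{2j+1}}-1)\norm{g_1}_{R_{2j+1}}^2.
\end{equation*}

Let $w_n=\norm{g_1}_{R_n}^2+\norm{g_2}_{R_n}^2$ and
$r_n=\norm{g_1-g_2}_{R_{n+1}\setminus R_n}^2$.  For both $k=1$ and $k=2$ we
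have $\abs{g_1}^2+\abs{g_2}^2\le3\abs{g_k}^2+2\abs{g_1-g_2}^2$.  So for every
$n\in\ZZ$,
\begin{equation*}
w_{n+1}\le\left(1+3(e^{\lambda_n}-1)\right)w_n+2r_n
\le e^{3\lambda_n}w_n+2r_n.
\end{equation*}
By dominated convergence, $w_n\to0$ as $n\to-\infty$.  Iterating, we find
\begin{equation*}
\norm{f}^2\le\lim_{n\to\infty}w_n
\le2\exp\Big(3\sum_n\lambda_n\Big)\norm{g_1-g_2}^2.
\end{equation*}
By \eqref{E:dyadic},
$\sum_n\lambda_n\le2a_0\theta\abs{S}+4a\abs{\Sigma}/\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
In view of Corollary \ref{C:lower}, only the upper bound is left.  We may
assume that $S$ and $\Sigma$ have positive measure.  Let $\kappa=\kappa(U)$,
and write $\F_U=\F_1\otimes T$ with $T=\F_{d-1}\otimes U$.  The kernels of $T$
and $\F_U$ are bounded by $\kappa$.  In particular, $T$ is of type
$(2\kappa^2,1/(2\kappa^2))$.  Proposition \ref{P:slicing} with
$\theta=4\kappa^2\abs{\Sigma}$ gives
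\begin{equation*}
\norm{f}^2\le2\exp\left(24a_0\kappa^2\abs{S}\abs{\Sigma}+6\right)
\norm{\F_Uf}_{\Sigma^c}^2
\end{equation*}
for $f$ vanishing outside $S$.  By Lemma \ref{L:small}, there is an absolute
constant $a_1$ such that $\F_d\otimes U$ is of type $(a_1\kappa^2,\infty)$
for every $d\ge1$.  This proves the theorem for $d=1$.

If $d\ge2$, the same conclusion applies to $T$ itself.  So we may use
Proposition \ref{P:slicing} again, now with $a=a_1\kappa^2$, $k_0=\infty$ and
$\theta=\kappa(\abs{\Sigma}/\abs{S})^{1/2}$.  This gives
\begin{equation*}
\Gamma_d(K)\le2\exp\left((6a_0+12a_1)\sqrt K\right).\qedhere
\end{equation*}
\end{proof}

\end{document}
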